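\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\kk}{\mathbf k}
\newcommand{\KK}{\mathbf K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\tx}{\tilde x}
\newcommand{\tu}{\tilde u}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{A fake quadric with trivial first homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a minimal complex surface of general type $S$ with the integral cohomology ring of $\mathbf{CP}^1\times\mathbf{CP}^1$. In particular $S$ is a fake quadric with $H_1(S;\mathbf Z)=0$. It is birational to a $5$-fold cover of a Dolgachev surface, branched along eight rational curves. The curves are lifted from characteristic $5$. The cover becomes inseparable there, and this is used to compute $H_1$.
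\end{abstract}

\maketitle

\section{Introduction}

A minimal complex surface of general type with $p_g=q=0$ and $K^2=8$ is called a fake quadric, since its Betti numbers are those of $\CP^1\times\CP^1$. Hirzebruch \cite[Problem~25]{Hir} asked whether a surface of general type can be homeomorphic to $\CP^1\times\CP^1$. The classical fake quadrics are quotients of the bidisk \cite{BCG,Shavel}. Szab\'o \cite{Sz1} found one that is not aspherical. Soon afterwards Borisov--Rito \cite{BR} and Szab\'o \cite{Sz2} found examples with finite fundamental group, the smallest having order $875$ and $H_1=(\ZZ/5)^2\oplus\ZZ/7$.

As far as we know, every fake quadric whose first homology has been computed has $H_1\ne0$; see for example the table in \cite{CKKL}. So it was open whether integral cohomology alone distinguishes the quadric from surfaces of general type. We show that it does not.

The construction starts from the elliptic pencil
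\begin{equation}\label{pencil}
T=\frac{(xu-1)^2(xu-i)^2}{(x^4-1)(u^4-1)}
\end{equation}
on $\PP^1\times\PP^1$. In characteristic $5$, with $i=2$, the curve $xu-x+2u=0$ passes through three base points and through the node of a singular member. This coincidence does not persist modulo $25$. We compensate by deforming the surface and making a logarithmic transform of order three near the singular member. The result is the following.

\begin{theorem}\label{main}
There is a complex Dolgachev surface $X$, with multiple fibers of multiplicities $2$ and $3$, that contains four disjoint chains, each made of a $(-3)$-curve and a $(-2)$-curve. The surface obtained by contracting these chains has a $5$-fold cyclic cover $S$, branched only at the four singular points, which is a smooth minimal surface of general type with
$$K_S^2=8,\qquad p_g(S)=0,\qquad H_1(S;\ZZ)=0$$
and with even intersection form. In particular
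$$H^*(S;\ZZ)\cong H^*(\CP^1\times\CP^1;\ZZ)$$
as graded rings.
\end{theorem}

This settles the homological form of Hirzebruch's question. It does not settle the question itself: we prove that $\pi_1(S)$ is perfect, but not that it is trivial. The proof uses no computer calculation.

Several of the ideas have earlier sources. Keum \cite{Keum} obtained a fake projective plane as a $7$-fold cover of a Dolgachev surface, and $S$ is an analogue of his example. The degeneration of a multiple fiber to a Wahl singularity is due to Kawamata \cite{Kaw}. Smoothings of such singularities were used to construct surfaces with $p_g=0$ by Lee--Park \cite{LP}, and in positive characteristic by Lee--Nakayama \cite{LN}. The description of degree-$p$ covers by their inseparable and Artin--Schreier reductions follows Raynaud \cite{Ray}.

Section 2 describes the configuration in characteristic $5$, and Section 3 lifts it to $X$. Section 4 constructs $S$ and shows that $H^1(S;\ZZ/5)=0$. Section 5 treats the other primes. There the main point is that the deck group acts trivially on the reduction of $S$, and that the vanishing cycles do not contribute to $H_1$.

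\section{A configuration in characteristic $5$}

Let $\kk=\overline{\FF}_5$ and let $W$ be its ring of Witt vectors. Let $i\in W$ be the square root of $-1$ with $i\equiv2$ mod $5$. We identify $\FF_5^*$ with the fourth roots of unity in $W$.

Let $Y_W$ be the blow-up of $\PP^1\times\PP^1$ over $W$ at the eight points with $x^4=1$ and $xu\in\{1,i\}$, and let $Y$ be its special fiber. For $c\in\FF_5^*$ consider the proper transforms
$$A_c:\ x=c,\qquad Z_c:\ u=c,\qquad G:\ xu=1,\qquad G':\ xu=i.$$
All of them are $(-2)$-curves. Put $I=\sum A_c+\sum Z_c$. The function \eqref{pencil} has divisor $2(G+G')-I$. It defines an elliptic fibration with a double fiber and a fiber $I$ of type $I_8$. The other fibers are irreducible, since the Picard number is $10$. The form
$$\Omega_0=\frac{dx\wedge du}{(xu-1)(xu-i)}$$
has divisor $-G-G'$. The automorphism $\sigma(x,u)=(ix,u/i)$ has order four and preserves $T$.

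At $o=(0,0)$ we have $T+1=(2-2i)xu$ up to terms of degree at least four. So the fiber $B=\{T=-1\}$ has a node at $o$, with branches tangent to the axes.

Let $\Gamma=\{x=0\}$. It has degree four over the $T$-line, and $T+1$ vanishes on it to order four at $o$. It meets each $Z_c$ and $G$ once, and misses the $A_c$.

For $k\in\FF_5^*$ let $D_k\subset Y$ be the proper transform of the curve
$$L_k=xu-kx+2u/k=0.$$
We have $\sigma^*L_k=L_{2k}$.

\begin{lemma}\label{config}
\begin{enumerate}
\item $D_k$ is a $(-1)$-curve of degree two over the $T$-line. It meets $A_{3/k}$, $Z_k$ and $G'$ once each, and misses the other components of $I+G+G'$.
\item $D_k$ passes through $o$ and is not tangent to an axis. The curves $D_k$ meet each other only at $o$, with $D_k\cdot D_{-k}=2$ and $D_k\cdot D_{2k}=1$.
\item The unique lift of $D_1$ to $Y_W\otimes W/25$ does not pass through $o$.
\end{enumerate}
\end{lemma}

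\begin{proof}
By symmetry take $k=1$. The curve $L_1=0$ contains the base points $(2,3)$, $(4,4)$, $(1,2)$ and the points $(3,\infty)$, $(\infty,1)$. This gives (1). The slope of $D_k$ at $o$ is $k^2/2$, and $L_2$ also vanishes at $(2,3)$. This gives (2).

The lift of $D_1$ comes from the $(1,1)$-curve through $(i,-i)$, $(-1,-1)$ and $(1,i)$. It contains $o$ exactly when these points are collinear in the coordinates $(1/x,1/u)$. The relevant determinant is $-2(1+2i)$. This is nonzero modulo $25$, because $(1+2i)(1-2i)=5$.
\end{proof}

Blow up $o$, with exceptional curve $E_1$. Then blow up $E_1\cap\Gamma$, with exceptional curve $E$. On the resulting surface $\widehat Y$ the proper transforms
\begin{equation}\label{chain}
E_1,\quad B,\quad \Gamma,\quad G
\end{equation}
form a chain of rational curves with squares $-2,-5,-2,-2$. Each $D_k$ becomes a $(-2)$-curve that meets this chain once, in $E_1$.

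Let $X_0$ be the surface obtained by contracting $E_1\cup B$ to a point $o_*$. This is the Wahl singularity $\frac19(1,2)$. We have $H^1(X_0,\cO)=H^2(X_0,\cO)=0$.

On $X_0$ put $\bar C_k=D_k+\Gamma$. Its pullback to $\widehat Y$ is $D_k+\Gamma+\frac13(2E_1+B)$. Hence
\begin{equation}\label{numbers}
\bar C_k^2=-3,\qquad \bar C_k\cdot\bar C_{-k}=0,\qquad \bar C_k\cdot\bar C_{2k}=-1,\qquad \bar C_k\cdot G=1 .
\end{equation}

\section{The Dolgachev surface}

We build a deformation of $X_0$ over $R=W[[\gamma,\kappa]]$. The parameter $\gamma$ deforms the double fiber and $\kappa$ smooths $o_*$. Then we show that $\bar C_1$ lifts over exactly one $W$-point of $R$.

\subsection*{The parameter $\gamma$}
Let $\bar Y$ be obtained from $Y$ by contracting $G$ to a node. Local-to-global obstructions to deforming the pair $(\bar Y,I)$ lie in $H^2(Y,T_Y(-\log(I+G)))$. Since $-K_Y$ is effective, the dual of this space embeds in $H^0(Y,\Omega^1_Y(\log(I+G)))$.

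The latter space vanishes because the nine components of $I+G$ are independent in $\operatorname{Pic}(Y)\otimes\kk$. Indeed, intersecting a relation with these components shows that it is a multiple of $I$, and $I$ has degree two on an exceptional curve.

The node has an equation $\alpha\beta=\delta^2$, where $\sigma$ acts on $\alpha,\delta,\beta$ by $i,i^2,i^3$. So its smoothing parameter is invariant. As $\sigma$ has order prime to $5$, the lift $\bar Y_W$ extends to a $\sigma$-equivariant deformation of $(\bar Y,I)$ over $W[[t']]$, with local equation $\alpha\beta=\delta^2-t'$.

Since $H^1(Y,-K_Y)=0$, the anticanonical divisor $G+G'$ lifts to a divisor $F_2$, and $\Omega_0$ lifts with it. Since $I$ lifts too, so does the $\sigma$-invariant fibration $T$.

Put $t'=\gamma^2$ and blow up the ideal $(\alpha,\delta-\gamma)$. This gives a smooth family $\cY$ over $W[[\gamma]]$ that extends $Y_W$. Away from $G$, it carries the action of $\sigma$ and is constant modulo $\gamma^2$.

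\subsection*{The parameter $\kappa$}
The fixed point $o$ lifts to a section of $\cY$, along which a fiber of $T$ has a node. The completion of $\cY$ along this fiber is the Tate curve $\cT=\mathbf G_m/t^{\ZZ}$, for a local coordinate $t$ on the base \cite[VII]{DR}. Write $\tu$ for the multiplicative coordinate and $\tx=t/\tu$. We choose them so that $\tx$ and $\tu$ are proportional to $x$ and $u$ to first order at $o$. Then $\sigma$ is the translation $\tu\mapsto\tu/i$.

Let $\cT'$ be the pullback of $\cT$ to $R[[s]]$ under $t=s^3+\kappa$. Write $p$ for its multiplicative coordinate and $q=t/p$. At the node it has the equation
\begin{equation}\label{cover}
pq=s^3+\kappa .
\end{equation}
Let $\mu_3$ act on $\cT'$ with weights $(-1,1,1)$ on $(p,q,s)$. The action is free except at $p=q=s=0$.

Over an Artinian quotient of $R$, translation by $s$, that is
$$\tu=ps,\qquad \tx=q/s,$$
identifies $\cT'/\mu_3$ with $\cT$ away from $t=0$. So we may replace the completion of $\cY$ along $B$ by $\cT'/\mu_3$, using formal gluing \cite{MB}. This gives a flat formal family over $R$, on which $\sigma$ acts near $s=0$ by $(p,q,s)\mapsto(p/i,iq,s)$. Let $F_3$ be the divisor $s=0$.

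For $\kappa=0$ this is a toric modification. Describe divisors by the orders of $(\tx,\tu)$ along them. The new fiber is the ray $(2,1)$, whose translate by the period is $(-1,4)$. The cone between these two rays is resolved by $(1,1)$ and $(0,1)$. The rays $(2,1)$, $(1,1)$, $(0,1)$ are $E$, $E_1$, $B$.

So the closed fiber of the family is $X_0$, the point $o_*$ is the origin of \eqref{cover}, and $F_3$ reduces to $E$. Near $o_*$ we always work $\mu_3$-equivariantly on \eqref{cover}.

\subsection*{Lifting the curve}
Near $o$ the curve $D_1$ has an equation
$$t=g(\tu)=g_2\tu^2+g_3\tu^3+\cdots,$$
and $D_4$ is given by $t=g(-\tu)$. By Lemma~\ref{config}(2), both $g_2$ and $g_3$ are nonzero. Along $\Gamma$ the function $t$ has order four.

On the cover \eqref{cover}, with $\kappa=0$, the two curves therefore become
$$D_1:\ s=g_2p^2+\cdots,\ \ q=O(p^5),\qquad\quad \Gamma:\ s=cq^4+\cdots,\ \ p=O(q^{11}),$$
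with $c\ne0$. Their union is the Cartier divisor
\begin{equation}\label{local}
s=H(p,q),\qquad H=g_2p^2+cq^4+\cdots,
\end{equation}
where $H$ has weight $1$ and no linear term. It is the nodal curve $pq=H^3$.

\begin{proposition}\label{lift}
There is a unique point $R\to W$ over which $\bar C_1$ lifts. At this point $\kappa$ is $5$ times a unit.
\end{proposition}

\begin{proof}
Let $N$ be the normal sheaf of $\bar C_1$. Near $o_*$ its sections are the variations of \eqref{local} by functions of weight $1$. These are multiples of $p^2$ on $D_1$ and multiples of $q$ on $\Gamma$, with no matching condition at the node. Now $s/p^2$ is a coordinate along $E_1$, and $(q^3,s/q)$ are coordinates on $\widehat Y$ at $B\cap\Gamma$. Hence
$$N=N_{D_1/\widehat Y}\oplus N_{\Gamma/\widehat Y}=\cO(-2)\oplus\cO(-2).$$
So $h^0(N)=0$ and $h^1(N)=2$. The lifts of $\bar C_1$ are therefore represented by $R/J$, for an ideal $J$ with two generators. We compute the first-order obstructions over $\kk$.

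In the direction $\gamma$ the family is constant away from $G$. So the obstruction on $D_1$ vanishes. Near $\Gamma\cap G$, the coordinate $\delta/\alpha$ of the constant family differs from the regular coordinate $(\delta-\gamma)/\alpha$ by $\gamma/\alpha$. So the obstruction on $\Gamma$ is a principal part with a simple pole. This is nonzero in $H^1(\cO(-2))$.

In the direction $\kappa$ the family is constant away from $E$, and $\bar C_1$ meets $E$ only at $o_*$. Lift $\bar C_1$ near $o_*$ by keeping the equation \eqref{local}. Up to regular normal variations, the branch $D_1$ is still $s^3=g(\tu)$, which now reads $t=g(\tu)+\kappa$. So the obstruction on $D_1$ is the principal part of the normal field $\partial/\partial t$, taken with $\tu$ fixed. By Serre duality we must pair it with a generator of $K_{\widehat Y}|_{D_1}$.

Choose a coordinate $\lambda$ on $D_1$ with its zero on $E_1$ and its pole on $G'$. These are the two ramification points of $T|_{D_1}$, so $t$ is an even function of $\lambda$. On $D_1$ the form $\Omega_0$ has a simple zero at $\lambda=0$ and a simple pole at $\lambda=\infty$. So $\Omega_0/\lambda$ is a generator. In Tate coordinates $\Omega_0=\psi(t)\,dt\wedge d\tu/\tu$ with $\psi(0)\neq0$. Write $\tu=a\lambda(1+b\lambda+\cdots)$. The pairing is
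$$\operatorname{Res}_{\lambda=0}\ \psi(t)\,\frac{d\tu}{\lambda\,\tu}=\psi(0)\,b .$$
Since $g(\tu)$ is even in $\lambda$, we have $2g_2b+g_3a=0$. Thus $b\ne0$.

It follows that $R/(5,J)=\kk$. So $R/J$ is a quotient of $W$. It has dimension at least $3-2=1$, and therefore equals $W$.

Finally suppose that $\kappa\equiv0$ mod $25$. Since also $\gamma^2\equiv0$, the family modulo $25$ is obtained, away from $G$, from $Y_W$ by the toric modification above. The lift of $\bar C_1$ is locally $pq=H^3$, with $H$ of weight $1$. This still has two branches through the origin. One of them gives a lift of $D_1$ through $o$, contrary to Lemma~\ref{config}(3).
\end{proof}

Let $\cX$ be the family over this point. Line bundles on $X_0$ lift uniquely, so $\cX$ is a projective $W$-scheme. It is smooth over $W$ away from $o_*$.

Let $\KK$ be the completed algebraic closure of the fraction field of $W$, and put $X=\cX_\KK$. We regard $X$ as a complex surface by choosing an isomorphism $\KK\cong\mathbf C$. Let $C_1\subset X$ be the lift of $\bar C_1$.

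\begin{proposition}\label{dolg}
$X$ is a simply connected minimal elliptic surface with $p_g=0$ and multiple fibers $2F_2$ and $3F_3$. The map $\sigma$ is an automorphism of $X$. The curves defined by $C_{2k}=\sigma^*C_k$ are four disjoint smooth rational curves of square $-3$, and
$$C_k\cdot A_c=\delta_{c,3/k},\qquad C_k\cdot Z_c=1+\delta_{c,k}.$$
Near $o_*$ the curve $C_k$ specializes to $\bar C_k$. For $k=1,4$ this holds everywhere.
\end{proposition}

\begin{proof}
Since $\kappa\ne0$, the surface $X$ is smooth. By semicontinuity $p_g=q=0$. We have $dt\wedge d\tu/\tu=3s^2\,ds\wedge dp/p$, so the divisor of $\Omega_0$ is $2F_3-F_2$. Thus $K_X$ is numerically $F/6$, where $F$ is a fiber.

So $X$ is minimal, and the canonical bundle formula shows that $2F_2$ and $3F_3$ are its only multiple fibers. Such a surface is simply connected \cite{Dol}. By minimality the birational map $\sigma$ is an automorphism.

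The curve $C_1$ has no vertical component, because $\bar C_1$ has none, and $C_1\cdot F=2+4=6$. The degree of every horizontal curve is divisible by $2$ and by $3$. Hence $C_1$ is reduced and irreducible. From $C_1^2=-3$ and $K_X\cdot C_1=1$ we see that it is smooth and rational.

The curve $C_k$ specializes to $\bar C_k+n_kG$, with $n_k\ge0$ and $n_1=0$. By \eqref{numbers}, the equation $C_k^2=-3$ forces $n_k\in\{0,1\}$. The inequality $0\le C_1\cdot C_2=n_2-1$ gives $C_1\cdot C_2=0$, and hence $C_k\cdot C_{2k}=0$ for all $k$. Then $0=C_2\cdot C_4=-n_4$, so $C_1\cdot C_4=0$ as well. The remaining numbers are read off on $X_0$.
\end{proof}

\section{The degree-$5$ cover}

On $X_0$ consider the function
$$\bar\varphi=\frac{L_1}{L_4}\cdot\frac{(xu-1)(xu-2)(x-3)(u-1)}{(x-1)(x-2)^2(u-2)(u-4)^2}.$$
It has order zero along $E$ and along the eight exceptional curves of $Y$. So its divisor is $\bar C_1-\bar C_4+G+G'+V$, where
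$$V=A_3-A_1-2A_2+Z_1-Z_2-2Z_4 .$$
Each of $\bar C_1$, $\bar C_4$, $G+G'$ and $V$ lifts to $\cX$, and $H^1(X_0,\cO)=0$. Hence $\bar\varphi$ lifts to a function $\varphi$ with divisor $C_1-C_4+F_2+V$. Put
$$f=T\,\varphi\,(\sigma^*\varphi)^2 .$$
Using $\sigma^*A_c=A_{3c}$ and $\sigma^*Z_c=Z_{2c}$, we find
\begin{equation}\label{divf}
\dv f\equiv\sum_{k\in\FF_5^*}\bigl(kC_k+3kA_{3/k}\bigr)\pmod 5 .
\end{equation}

Contract the four chains $C_k\cup A_{3/k}$. This gives a surface $\bar X$ with four singular points of type $\frac15(1,2)$. Let $X^\circ$ be its smooth locus, and let $S$ be the normalization of $\bar X$ in the extension generated by $f^{1/5}$.

\begin{proposition}\label{five}
$S$ is a smooth minimal surface of general type with $K_S^2=8$ and $e(S)=4$. Its canonical class is divisible by two, and $H^1(S;\ZZ/5)=0$.
\end{proposition}

\begin{proof}
By \eqref{divf} the cover is unramified over $X^\circ$. At each singular point the local fundamental group $\ZZ/5$ maps onto the deck group. So $S$ is smooth, and $K_S$ is the pullback of $K_{\bar X}$.

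The pullback of $K_{\bar X}$ to $X$ is $K_X+\frac15\sum(2C_k+A_{3/k})$. This is nef and has square $8/5$. Hence $S$ is minimal of general type with $K_S^2=8$. Also $e(X^\circ)=12-4\cdot3=0$, so $e(S)=4$.

On $Y$, the divisors $\sum A_c$ and $G+G'$ have bidegrees $(4,0)$ and $(2,2)$, and each has multiplicity one at the eight base points. So their sum is divisible by two. The same holds in $\operatorname{Pic}X_0$, since the local class group at $o_*$ has odd order, and therefore it holds on $X$. As $K_X=2F_3-F_2$, the class $K_X$ is divisible by two on $X^\circ$. So $K_S$ is divisible by two.

Since $X$ is simply connected, the elements of $H^1(X^\circ;\ZZ/5)$ correspond to the combinations $\sum(c_kC_k+a_kA_{3/k})$ that vanish in $H^2(X;\ZZ/5)$. Intersecting with $A_{3/k}$ gives $c_k=2a_k$. The curve $Z_b$ meets $A_{3/b}$ and $A_{3/(2b)}$, so intersecting with it gives
$$2\sum_k a_k+3a_b+a_{2b}=0 .$$
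Summing over $b$ shows that $\sum a_k=0$, and then $a_{2b}=2a_b$. So $H^1(X^\circ;\ZZ/5)$ has dimension one.

The deck group has a fixed point, so $\pi_1(X^\circ)=\pi_1(S)\rtimes\ZZ/5$. Thus the coinvariants of $\ZZ/5$ on $H_1(S;\ZZ/5)$ vanish. A $5$-group has nonzero coinvariants on every nonzero finite $\FF_5$-module. Hence $H_1(S;\ZZ/5)=0$.
\end{proof}

\section{Torsion prime to $5$}

Fix a prime $\ell\ne5$ and a class $\tau\in H^1(S;\ZZ/\ell)$. We will show that $\tau$ is invariant under the deck group. We pull it back to the normalization $\widetilde S$ of $X$ in the function field of $S$, and regard $X$ and $\widetilde S$ as analytic spaces over $\KK$.

Normalize the valuation by $\val5=1$. We write $O(5^a)$ for a quantity of valuation at least $a$, and $o(1)$ for one of positive valuation. If $\val z>5/4$, the binomial series gives a fifth root of $1+z$.

We use the following standard facts about \'etale cohomology with coefficients in $\ZZ/\ell\cong\mu_\ell$; see \cite{Ber1,Ber2}.
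\begin{itemize}
\item An open polydisk has $H^1=0$. An affinoid with smooth reduction has the same $H^1$ as its reduction.
\item On an annulus or a circle, $H^1$ is generated by the Kummer class of the coordinate. We call the coefficient of a class its \emph{winding number}. The K\"unneth formula holds for the product of a circle and a curve.
\item On a complete curve with finitely many disks removed, the winding numbers around the disks add up to zero.
\end{itemize}

The reduction $\bar f$ of $f$ equals $\prod_kL_k^k\prod_c(x-c)^{-1/c}$ up to fifth powers, where the exponents are read modulo $5$. The reduction of the cover is smooth wherever $\eta=d\bar f/\bar f$ is regular and nonzero. So we first find the zeros of $\eta$.

\begin{lemma}\label{eta}
The form $\eta$ has finitely many zeros on $X_0\setminus(E\cup\Gamma\cup G)$. Along $E$,
$$\eta=d\bigl(x^2/u+\text{terms of order at least }4\bigr).$$
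\end{lemma}

\begin{proof}
In the coordinates $\bar x=1/x$ and $\bar u=1/u$,
$$\eta=\sum_k\frac{2\,d\bar x-k^2\,d\bar u}{1-k\bar u+2\bar x/k}+\sum_c\frac{d\bar x}{1-c\bar x}.$$
At the points of $\bar x=0$ this equals
$$\frac{(2+\bar u^4)\,d\bar x+\bar u^2\,d\bar u}{1-\bar u^4},$$
which has no zero, even at $\bar u=\infty$. So a curve of zeros in $Y$ lies in a fiber of $x$.

At the points of $\bar u=0$ the coefficient of $d\bar x$ is $2/(1-\bar x^4)$. This excludes the smooth fibers other than $\Gamma$. The remaining components of fibers are the $A_c$ and the exceptional curves meeting them. They are excluded because $\eta$ has a logarithmic pole along $A_c$ with nonzero residue.

Along $E$ the functions $x$ and $u$ have orders $2$ and $1$, and
$$L_k=(2u/k)\,(1+3kx-3k^2x/u).$$
In $\sum_kk\log(1+3kx-3k^2x/u)$ the only term of order at most three that survives the sum over $k$ is $36\,x^2/u=x^2/u$. The factors $x-c$ contribute only in order six.
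\end{proof}

So there are vanishing cycles along $E$, and we must show that $\tau$ is trivial on them. For this we need to know $f$ near $F_3$.

Put $P=p^3$, $Q=q^3$ and $z=s/q^4$. These are $\mu_3$-invariant. The curve $F_3$ is the Tate curve $\mathbf G_m/\kappa^{3\ZZ}$ with coordinate $Q=\kappa^3/P$. Consider the affinoid
$$\cD=\{\val Q=1,\ \val z\ge0\}\subset X.$$
It reduces to $o_*$, and meets $F_3$ in the circle $z=0$.

\begin{lemma}\label{estimate}
The curves $C_k\cap\cD$ are graphs $z=z_k(Q)$, with
\begin{gather*}
z_1,\,z_4=c+g_2\kappa^2Q^{-2}+o(1),\qquad z_2,\,z_3=c-g_2\kappa^2Q^{-2}+o(1),\\
z_1-z_4,\ \ z_2-z_3=(\text{unit of }W)\cdot\kappa^5Q^{-3}\,(1+o(1)).
\end{gather*}
After multiplying $f$ by a constant,
$$f=\frac{z-z_1}{z-z_4}\left(\frac{z-z_2}{z-z_3}\right)^{2}\bigl(1+O(5^2)\bigr)\quad\text{on }\cD,$$
and $f=1+O(5^2)$ on $F_3\setminus\cD$.
\end{lemma}

\begin{proof}
On $\cD$ we have $\val q=\frac13$, $\val p=\frac23$ and $\val s\ge\frac43$. Let $h_1=s-H(p,q)$ be the equation of $C_1$ near $o_*$, and put $h_{2k}=\sigma^*h_k$.

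The monomials of weight $1$ in $p,q$, other than $q$, $p^2$, $pq^2$, $q^4$, have valuation at least $\frac73$. The coefficient of $q$ in $H$ is divisible by $5$. So $C_1\cap\cD$ is a graph with
$$z_1=c+g_2\kappa^2Q^{-2}+\varepsilon Q^{-1}+o(1),\qquad \varepsilon\in5W.$$
Also $z_{2k}(Q)=z_k(i^3Q)$ and $h_k=q^4(z-z_k)(1+O(5^2))$.

The curve $h_1=0$ over $o_*$ is the open annulus $pq=H^3+\kappa$. One of its ends corresponds to $D_1$, and $p$ is a coordinate on the subannulus between that end and $\cD$. The function $h_4$ has no zero on the annulus, because $C_1$ and $C_4$ are disjoint. Its reduction vanishes on $D_1$ to order exactly five in $p$, because $g_3\ne0$.

Hence $h_4$ is a unit of $W$ times $p^5(1+o(1))$ on this subannulus. Dividing by $q^4$ gives the formula for $z_1-z_4$, and applying $\sigma$ gives the one for $z_2-z_3$. In particular $\varepsilon Q^{-1}=o(1)$.

We have $C_1\cdot F_3=2$. So the zeros of $\varphi$ on $F_3$ are the two zeros $Q_1,Q_2$ of $z_1$, and its poles are $-Q_1,-Q_2$. The estimate for $z_1-z_4$ gives $-Q_2/Q_1=1+O(5^2)$. Let $\theta$ be the theta function of $F_3$. Then
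$$\varphi|_{F_3}=\text{const}\cdot\frac{\theta(Q/Q_1)\,\theta(Q/Q_2)}{\theta(-Q/Q_2)\,\theta(-Q/Q_1)} .$$
By the product formula for $\theta$, the fraction is $1+O(5^2)$ outside the residue disks of $Q_1$ and $Q_2$.

The function $\varphi h_4/h_1$ is an invariant unit in the complete local ring of \eqref{cover}. On $\cD$ the only nonconstant invariant monomials of valuation less than two are $pq=\kappa+s^3$ and $Q$. So this unit has the form $\text{const}\cdot(1+aQ+O(5^2))$. Restricting to $F_3$ shows that $aQ=O(5^2)$. Thus
$$\varphi=\text{const}\cdot\frac{z-z_1}{z-z_4}\,\bigl(1+O(5^2)\bigr)\quad\text{on }\cD.$$
Apply $\sigma$ to get the estimates for $\sigma^*\varphi$. Finally $T$ is a unit power series in $t=\kappa+s^3$. So it is constant on $F_3$, and constant up to $O(5^4)$ on $\cD$.
\end{proof}

Over the annulus $F_3\setminus\cD$ the cover therefore splits into five sheets. They are indexed by the fifth root of unity to which $f^{1/5}$ is closest. Let $a_j$ be the winding number of $\tau$ on the $j$th sheet, with respect to $Q$.

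\begin{lemma}\label{winding}
If $\ell$ is odd, then $a_j$ is independent of $j$.
\end{lemma}

\begin{proof}
Use the coordinate $y=(z-z_1)/(z_2-z_1)$ on $\cD$. Let $\cD^\circ$ be the complement of the regions $\val y>\frac12$ and $\val(y-1)>\frac12$. It is the product of the $Q$-circle and a disk with two holes. By Lemma~\ref{estimate} we have $f=1+O(5^{3/2})$ on $\cD^\circ$, so the five sheets extend over $\cD^\circ$.

On the $j$th sheet, $\tau$ is the Kummer class of
$$Q^{a_j}\,y^{b_j}\,(y-1)^{b_j'}$$
for some $b_j,b'_j\in\ZZ/\ell$. The first exponent is $a_j$ because, on $F_3$, the reductions of $y$ and $y-1$ are nonzero and finite at $Q/\kappa=0$.

Each of $y$ and $y-1$ has two simple zeros on $F_3\cap\cD$. So the sheets cover $F_3$ with four disks removed. Adding the winding numbers around these disks gives
\begin{equation}\label{recip}
2b_j+2b_j'=0 .
\end{equation}

Now consider the region $\val y\ge\frac12$. The curve $C_1$ is $y=0$. The curve $C_4$ is $y=y_4(Q)$, where $y_4$ is a unit times $\kappa^3Q^{-1}(1+o(1))$. Put $y=y_4(Q)\,y'$. By Lemma~\ref{estimate}, on this region $f$ equals $y'/(y'-1)$ times a fifth power.

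So the preimage of the region in $\widetilde S$ is the product of the $Q$-circle and the connected curve
$$w^5=y'/(y'-1),\qquad \val y'\ge-\tfrac32 .$$
The winding number of $\tau$ along the circle is the same at all points of this curve. At a point with $\val y'=-\frac32$ on the $j$th sheet, it equals $a_j-b_j$. Hence $a_j-b_j$ is independent of $j$.

The same argument near $y=1$ shows that $a_j-b_j'$ is independent of $j$. By \eqref{recip}, so is $4a_j$.
\end{proof}

Along $E\setminus\{o_*\}$ the functions $P$ and $\tu$ are coordinates on $\cX$, with $P$ a unit and $F_3=\{\tu=0\}$. On the special fiber $\tx=\tu^2/P$. Lemmas~\ref{eta} and~\ref{estimate} give
\begin{equation}\label{expand}
f=\sum_{n\ge0} f_n(P)\,\tu^n,\qquad f_0\equiv1\bmod 25,\qquad (f_1,f_2,f_3)\equiv(0,0,c_0P^{-2})\bmod 5,
\end{equation}
with $c_0\neq0$.

\begin{lemma}\label{disks}
Let $\Delta\subset X$ be an open disk with parameter $\tu$, given by $P=P(\tu)$ for a unit $P(\tu)\in W[[\tu]]$. Then $\tau$ is trivial on the preimage of $\Delta$ in $\widetilde S$.
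\end{lemma}

\begin{proof}
Choose $\pi$ with $\pi^4=-5$. Over the affinoid $\{\val P=0,\ \val\tu\ge\frac5{12}\}$ write $f^{1/5}=1+\pi w$ and $c_0\tu^3=\pi^5v^3$. By \eqref{expand}, the cover of this affinoid has the smooth reduction
$$\Xi:\quad w^5-w=v^3P^{-2}.$$
So $\tau$ is given there by a class on $\Xi$.

The functions $w$ and $v/P$ identify the open set $\{v\ne0\}$ with $(\mathbf A^1\setminus\FF_5)\times\mathbf G_m$. So $\tau$ is the Kummer class of
$$(v/P)^n\prod_{j\in\FF_5}(w-j)^{n_j}.$$
It is unramified along the five curves $\{v=0,\ w=j\}$, which means that $3n_j+n=0$. Its restriction to the $j$th of these curves is then the class of $P^{n_j}$.

These five curves are the reductions of the five sheets over the circle $\val P=0$ in $F_3\setminus\cD$. Hence $n_j=-a_j$, for a suitable numbering of the sheets.

If $\ell\ne3$, the equations $3n_j+n=0$ show that $n_j$ is independent of $j$. If $\ell=3$, this is Lemma~\ref{winding}. In both cases $\tau$ is the class of
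$$(w^5-w)^{n_0}(v/P)^{-3n_0}=P^{n_0}.$$
On $\Delta$ the function $P$ is an $\ell$th power. So $\tau$ is trivial over the closed subdisk $\val\tu\ge\frac5{12}$.

On the annulus $0<\val\tu<\frac5{12}$, formula \eqref{expand} gives $f/f(0)=1+u_1^3$ for a coordinate $u_1$. The cover $w_1^5=1+u_1^3$ is again an annulus. Indeed $w_1^5-1=(w_1-1)^5(1+o(1))$ on it, so a cube root of $w_1-1$ is a coordinate. This annulus is attached to the preimage of the closed subdisk along one end. Hence $\tau$ has winding number zero on it, and is trivial on the union.
\end{proof}

\begin{proposition}\label{prime}
$H^1(S;\ZZ/\ell)=0$ for every prime $\ell\ne5$.
\end{proposition}

\begin{proof}
The chain \eqref{chain} contracts to a rational singularity \cite{Artin}. Take a very ample line bundle with $H^1=0$ on the contracted surface, and pull it back to $X_0$. It still has $H^1=0$, so it lifts to $\cX$ together with its sections.

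A general section cuts out a smooth curve $\Lambda_0\subset X_0$ disjoint from $\Gamma\cup G$. It is transverse to $E$, the $D_k$ and the $A_c$, and avoids the points where these curves meet. By Lemma~\ref{eta} it also avoids the zeros of $\eta$ outside $E$. Lift it to a curve $\Lambda\subset X$ with good reduction $\Lambda_0$, and let $\widetilde\Lambda$ be its preimage in $\widetilde S$.

The curve $\Lambda$ is nef and big. So the preimage of $\widetilde\Lambda$ in any connected finite cover of $\widetilde S$ is connected. Hence
$$H^1(S;\ZZ/\ell)\longrightarrow H^1(\widetilde\Lambda;\ZZ/\ell)$$
is injective.

We claim that $\tau$ is trivial over the residue disk in $\Lambda$ of every point $m\in\Lambda_0$. For $m\in E$ this is Lemma~\ref{disks}. For $m\notin E$, the cover of $\cX$ near $m$ is obtained by taking a fifth root of a function whose reduction has nonzero differential at $m$. This function is either a unit, where we use $\eta(m)\ne0$, or an equation of a branch curve. So the cover is smooth over $W$ at the unique point above $m$. The preimage of the residue class of $m$ in $X$ is then an open bidisk, on which $\tau$ is trivial. This proves the claim.

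The function $\bar f$ is not a fifth power on $\Lambda_0$, since it has a simple zero at each point of $\Lambda_0\cap D_1$. So there is a single point $\xi$ of the analytic curve $\widetilde\Lambda$ above the generic point of $\Lambda_0$. The extension of residue fields at $\xi$ is purely inseparable.

A deck transformation $\rho$ therefore acts trivially on the residue field at $\xi$. The value group is divisible, so $\rho^*\tau-\tau$ is trivial at $\xi$, and hence in a neighborhood of $\xi$. By the claim it is also trivial on the preimage of each residue disk. Each such preimage is attached to $\xi$ along a single end, again by inseparability. So the trivializations can be glued, and $\rho^*\tau-\tau$ vanishes on $\widetilde\Lambda$. By injectivity it vanishes on $S$.

Thus $\tau$ is invariant under the deck group. Since $\ell\ne5$, it comes from $H^1(X^\circ;\ZZ/\ell)$. But $X$ is simply connected, so $H_1(X^\circ;\ZZ)$ is generated by the meridians of the four chains, and these are killed by $5$. Therefore $\tau=0$.
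\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The surface $X$ is given by Proposition~\ref{dolg}. By Propositions~\ref{five} and~\ref{prime}, $H^1(S;\ZZ/\ell)=0$ for every prime $\ell$. So $H_1(S;\ZZ)=0$, and $H^*(S;\ZZ)$ is torsion-free.

From $K_S^2=8$ and $e(S)=4$ we get $p_g(S)=0$, $b_2(S)=2$ and signature zero. Since $K_S$ is divisible by two, the intersection form is even. It is therefore the hyperbolic plane.
\end{proof}

\begin{remark}
By the proof of Proposition~\ref{five}, $X^\circ$ has only one connected unramified cyclic cover of degree five. So $\sigma$ lifts to $S$. It multiplies the class of \eqref{divf} by an element of order four in $\FF_5^*$. Hence the Frobenius group $\ZZ/5\rtimes\ZZ/4$ acts on $S$.
\end{remark}

\begin{remark}
By Freedman's theorem, $S$ is homeomorphic to $\CP^1\times\CP^1$ if and only if the perfect group $\pi_1(S)$ is trivial. The argument of Section 5 says nothing about covers with a nonabelian simple deck group of order divisible by $5$. We expect that $\pi_1(S)$ surjects onto the icosahedral group, but we do not prove this here.
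\end{remark}

\end{document}
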